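\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\se}{\stackrel{s}{\hookrightarrow}}

\title{Unobstructed Embeddings in Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
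\keywords{symplectic embeddings in four dimensions, infinite staircases, almost toric fibrations, nodal slides}
\subjclass{53D05}

\begin{document}

\begin{abstract}
A rational symplectic four-manifold is unobstructed if it is fully filled by the ellipsoid at the accumulation point of Cristofaro-Gardiner, Holm, Mandini and Pires. Magill (arXiv:2204.12460) showed that certain Hirzebruch surfaces are unobstructed by constructing almost toric base diagrams that converge to a triangle. She recently conjectured (arXiv:2611.10270) that such diagrams exist for every unobstructed almost toric manifold with a Delzant corner. We prove this conjecture, and show that nodal slides compute the ellipsoid embedding function up to the accumulation point. We then show that an unobstructed rational symplectic class with irrational accumulation point is monotone, and that no staircase accumulates at a rational point. This proves the conjecture of Cristofaro-Gardiner, Holm, Mandini and Pires that a rational convex toric domain with an infinite staircase is reflexive.
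\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\om)$ be a closed rational symplectic four-manifold, that is, $S^2\times S^2$ or a blowup of $\CP^2$. For $x,y>0$, let $E(x,y)\subset\C^2$ be the open ellipsoid $\pi|\zeta_1|^2/x+\pi|\zeta_2|^2/y<1$. The {\bf ellipsoid embedding function} of $M$ is
\[ c_M(z):=\inf\{\lambda \mid E(1,z)\se (M,\lambda\om)\},\qquad z\ge 1. \]
We say that $E(x,y)$ {\bf fits} in $M$ if $E(tx,ty)\se M$ for all $t<1$. Put $\vol:=[\om]^2$ and $\per:=c_1\cdot[\om]$. We assume throughout that $\per>0$, as is the case when $M$ is toric. Comparing volumes gives $c_M(z)\ge V_M(z):=\sqrt{z/\vol}$. If $c_M$ has infinitely many nonsmooth points, we say that $M$ has an {\bf infinite staircase}. The first example was $\CP^2$, found by McDuff and Schlenk \cite{ball}.

When $\per^2\ge4\vol$, define $0<x_0\le y_0$ and the {\bf accumulation point} by
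\[ x_0+y_0=\per,\qquad x_0y_0=\vol,\qquad \acc(M):=y_0/x_0. \]
We call $M$ {\bf unobstructed} if $\acc(M)$ is defined and $E(x_0,y_0)$ fits, which means that $c_M=V_M$ at $\acc(M)$. By \cite[Thm.~1.13 and \S1.3]{AADT}, a manifold with an infinite staircase is unobstructed, and the nonsmooth points of $c_M$ accumulate only at $\acc(M)$.

Let $H_b$ be the blowup of $\CP^2_1$ of size $b$. Magill \cite[Thm.~1.1]{M1} proved that $H_b$ is unobstructed for a countable family of irrational $b$, by mutating almost toric base diagrams until they converge to a triangle. This was an ingredient in the classification of the unobstructed $H_b$ and of their staircases in \cite{MMW,MPW}, which built on \cite{ICERM,MM}. More general mutation sequences are studied in \cite{M2}. The strongest results so far are in \cite{M3}. There Magill shows that a triangular limit always implies that $M$ is unobstructed, proves the converse for $H_b$ case by case from the classification, and conjectures the converse in general.

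Recall that a {\bf base diagram} is a convex polygon with nodes, each joined to the boundary by a cut along its eigenline. It is in {\bf standard position} if the origin $O$ is a Delzant vertex at which no cut ends, and the two edges at $O$ lie on the positive axes. Let $T(x,y)$ be the triangle with vertices $O$, $(x,0)$ and $(0,y)$. Following \cite{M3}, diagrams in standard position {\bf converge nontrivially} to $T(x,y)$ if the polygons converge to it in the Hausdorff topology, the far ends of their axis edges converge to $(x,0)$ and $(0,y)$, and no polygon occurs infinitely often. Our main theorem, proved in Section~\ref{sec:main}, is Magill's conjecture.

\begin{thm}\label{thm:main}
Suppose that $M$ has an almost toric fibration over a disc with at least one Delzant corner. Then $M$ is unobstructed if and only if it has base diagrams in standard position that converge nontrivially to a triangle. In that case the diagrams can be obtained from the given fibration by nodal trades and nodal slides, with limit $T(x_0,y_0)$.
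\end{thm}

The proof uses no classification of obstructions. We grow a triangle from the corner and push the nodes ahead of its hypotenuse. The same construction computes $c_M$ on $[1,\acc(M)]$, because every ellipsoid that fits and has eccentricity in this range satisfies $x+y\le\per$. Quasi-perfect classes and visible triangles are defined in Section~\ref{sec:background}.

\begin{thm}\label{thm:slides}
Let $M$ be as in Theorem~\ref{thm:main}, and let $x+y\le\per$. The following are equivalent:
\begin{itemize}
\item[{\rm(i)}] $E(x,y)$ fits in $M$;
\item[{\rm(ii)}] $\min(px,qy)\le\om\cdot A$ for every quasi-perfect class $(A;p,q)$;
\item[{\rm(iii)}] for every $t<1$, the triangle $T(tx,ty)$ is visible after nodal trades and slides.
\end{itemize}
\end{thm}

For $H_b$ at the point $(x_0,y_0)$, the equivalence of (i) and (ii) was proved in \cite{MMW}.

The $b$-values in \cite{M1} are all irrational. In Sections~\ref{sec:irr} and \ref{sec:rat} we show that this reflects a general rigidity. No fibration is assumed here.

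\begin{thm}\label{thm:rigid}
Let $M$ be unobstructed.
\begin{itemize}
\item[{\rm(i)}] If $\acc(M)$ is irrational and $[\om]$ is a multiple of a rational class, then $[\om]$ is a multiple of $c_1$.
\item[{\rm(ii)}] If $\acc(M)$ is rational, then $c_M$ is affine on a one-sided neighborhood of $\acc(M)$ on each side. In particular, $M$ has no infinite staircase.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:reflexive}
If $[\om]$ is a multiple of a rational class, then $M$ has an infinite staircase if and only if $M$ is monotone and $c_1^2\ge5$. If a rational convex toric domain has an infinite staircase, then its moment polygon is a scaling of a reflexive polygon.
\end{cor}

The second statement is \cite[Conj.~1.23]{AADT}. It was known for ellipsoids \cite{CGs}, for integral polydisks \cite{CGFS} and for $H_b$ \cite{MPW}. Part (ii) of Theorem~\ref{thm:rigid} was predicted in \cite[Rmk.~1.2.2]{MPW}, and special cases appear in \cite{CGs,ICERM,MPW}.

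Two natural strengthenings of these theorems fail, as we show in Section~\ref{sec:stairs}.

\begin{prop}\label{prop:examples}
{\rm(i)} For $b=5/8$ we have $7<\acc(H_b)$, but the triangles spanned by the axis edges of base diagrams in standard position do not compute $c_{H_b}(7)$, even in the limit.

{\rm(ii)} There is an unobstructed two-fold blowup of $\CP^2$ with irrational accumulation point and no infinite staircase.
\end{prop}

In \cite[Conj.~1.2]{M1} it is conjectured that mutations compute $c_{H_b}$ on $[1,\acc(H_b))$. By (i) this is false if one uses only the triangles $OXY$ of the mutated quadrilaterals. Theorem~\ref{thm:slides} shows that it becomes true, for every toric surface, once slides may stop in the interior. Part (ii) answers negatively the expectation in \cite[Rmk.~1.2.2]{MPW} that the staircase criterion for $H_b$ extends to all toric blowups.

\begin{rmk}\rm {\bf (Related ideas and open questions)}
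(i) Reading embeddings off almost toric diagrams goes back to \cite{CV,AADT}. We use the visible curves of McDuff and Siegel \cite{McSi}, whose work also features weighted blowups at the node of an anticanonical curve. Sliding nodes along a moving front is close in spirit to Schmitz's nodal tangles \cite{Sch}. The bilinear form in Section~\ref{sec:irr} is modelled on the Euler form of an exceptional collection, and our first basis on the toric systems of \cite{HP}.

(ii) We do not prove that the diagrams in Theorem~\ref{thm:main} are joined by mutations of polygons, since our slides pass through more general positions. We also do not decide which unobstructed irrational classes have staircases.
\end{rmk}

\section{Background and Definitions}\label{sec:background}

\subsection{Classes and obstructions}
We identify $H^2$ with $H_2$ and write $\om$ for $[\om]$. The Hodge inequality says that $A^2\le(\om\cdot A)^2/\vol$, with equality only for multiples of $\om$. Let $M_k$ be the $k$-fold blowup of $M$, with new exceptional classes $E_1,\dots,E_k$. A class on $M_k$ is {\bf symplectic} if it contains a symplectic form with the standard $c_1$, and {\bf nef} if it is a limit of such classes. The {\bf weight sequence} $\bw(x,y)=\bw(y,x)=(w_1,w_2,\dots)$ is defined by $\bw(x,y)=(x,\bw(x,y-x))$ for $0<x\le y$, and $\bw(0,y)=\emptyset$. It satisfies $\sum w_i^2=xy$, and $\sum w_i=x+y-\gcd(x,y)$ for integers $x,y$. We use three standard facts.

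\begin{itemize}
\item[(F1)] A class $\alpha$ with $\alpha\cdot\om>0$ is symplectic if and only if $\alpha^2>0$ and $\alpha\cdot C>0$ for every exceptional class $C$. It is nef if and only if these inequalities hold weakly. Blowups of size zero do not affect nefness, and distinct exceptional classes intersect nonnegatively \cite{LL}.
\item[(F2)] Let $C\ne0$ be an integral class with $C^2+c_1\cdot C\ge0$, and suppose $(c_1+C)\cdot\alpha>0$ for one symplectic class $\alpha$. Then $C$ has nonzero Gromov invariant, so it is positive on every symplectic class \cite{LL}.
\item[(F3)] $E(x,y)$ fits in $M$ if and only if $\om-\sum_{i\le k}w_iE_i$ is nef for all $k$, where $(w_i)=\bw(x,y)$. The same criterion holds for a finite type convex toric domain, with $\om$ the class given by its negative weight expansion \cite{Mell,CG,AADT}.
\end{itemize}

\begin{definition}
A {\bf quasi-perfect class} is a triple $(A;p,q)$, where $A\in H_2(M;\Z)$ and $p,q$ are positive integers, such that $A^2=pq-1$, $c_1\cdot A=p+q$ and $\om\cdot A>0$.
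\end{definition}

\begin{lemma}\label{lem:obs}
If $E(x,y)$ fits and $(A;p,q)$ is quasi-perfect, then $\min(px,qy)\le\om\cdot A$.
\end{lemma}
\begin{proof}
Let $(m_i)=\bw(q,p)$ and $s=\min(x/q,y/p)$. Since $E(sq,sp)\subset E(x,y)$, the class $\om-s\sum m_iE_i$ is nef. The class $C=A-\sum m_iE_i$ has $C^2=-1$ and $c_1\cdot C\ge1$, and (F2) applies to it with $\alpha$ close to $\om$. Hence $\om\cdot A\ge spq$.
\end{proof}

\subsection{Almost toric bases}
For background see \cite{S,E}. Suppose that $M$ is as in Theorem~\ref{thm:main}. Choose a corner $O$, and remove the other corners by nodal trades. The base is then an integral affine disc of area $\vol/2$ with finitely many nodes, and its boundary has affine length $\per$. We use standard coordinates $(u,v)$ at $O$. A nodal slide moves a node along its eigenline. It changes the affine structure only along the segment traversed, and it does not change $(M,\om)$ \cite[Prop.~6.2]{S}.

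If a node is slid until it meets the boundary, it creates a convex corner there, or sharpens an existing one. We then call it {\bf frozen}, and no longer count it among the nodes.

\begin{definition}
A {\bf base} is a disc obtained from the given one by slides and freezings, with no node frozen at $O$. The triangle $T(x,y)$ is {\bf visible} in a base if the standard chart at $O$ extends to an embedding of this closed triangle whose image contains no node and no frozen corner.
\end{definition}

Pushing the frozen nodes back a short distance returns an almost toric fibration on $M$. So if $T(x,y)$ is visible, then $E(x,y)\se M$. A base without nodes is flat with locally convex boundary, and is therefore a convex polygon. Pushing its frozen nodes back gives a base diagram in standard position, in which several cuts may end at one vertex.

We need the following visible curves from \cite[\S5.1]{McSi}; see also \cite[\S2]{M3}.
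\begin{itemize}
\item[(F4)] Let $p,q>0$ be coprime. Suppose that a straight segment in the standard chart joins $O$ to a node with eigenline $pu+qv=a$, and meets no other node. Then $M$ contains a rational symplectic curve of area $a$ and Chern number $p+q$ whose only singularity is a $(p,q)$-cusp. By adjunction its class is quasi-perfect. If instead $pu+qv=a$ is an edge of a base diagram, there is such a curve with Chern number $p+q+1$ and square $pq$.
\end{itemize}

\section{The Result of Nodal Slides}\label{sec:result}

The next proposition describes what happens when a visible triangle is enlarged. Its proof is in Section~\ref{sec:details}.

\begin{prop}\label{prop:sweep}
Let $T=T(x,y)$ be visible in a base $B$ with at least one node. Assume that $z=y/x$ is rational, and put $H(u,v)=zu+v$. By nodal slides in $B\smallsetminus T$, one can enlarge $T$ through a continuous increasing family of convex polygons $S_t$, $y\le t\le t_*$, mapped affinely to the base, as follows. One side of $S_t$, the {\bf chord}, lies on $H=t$. The other sides map to the boundary, and $H$ increases strictly along both arcs from $O$ to the chord. For $t<t_*$ the map is injective, and $S_t$ contains no nodes off the chord. At time $t_*$ one of the following holds.
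\begin{itemize}
\item[{\rm(a)}] A node can be frozen by slides that avoid $T$.
\item[{\rm(b)}] The two ends of the chord meet, and there they bound a sector of positive angle outside $S_{t_*}$. In particular, $S_{t_*}$ has area less than $\vol/2$.
\end{itemize}
Moreover, if $B$ has no frozen nodes and the ends have not met at time $t_*$, then $S_{t_*}=T(x',y')$ and some quasi-perfect class has $\om\cdot A=\min(px',qy')$.
\end{prop}

We call this process the {\bf sweep} of slope $z$.

\begin{proof}[Proof of Theorem~\ref{thm:slides}]
We have seen that (iii) implies (i), and that (i) implies (ii). Assume (ii) and let $t<1$. Choose $x''\in(tx,x)$ and $y''\in(ty,y)$ with rational ratio. A small multiple of $T(x'',y'')$ is visible, and we sweep from it. Suppose the sweep stopped at $T(x',y')\subset T(x'',y'')$. Then $x'+y'<\per$, so the ends have not met, and we obtain a class that violates (ii). Hence the sweep passes $T(x'',y'')$, and $T(tx,ty)$ becomes visible.
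\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

A nontrivial triangular limit implies that $M$ is unobstructed by the first theorem of \cite{M3}. Assume conversely that $M$ is unobstructed. Write $z=y_0/x_0$ and $T_t=T(tx_0,ty_0)$. Let $j$ be the largest integer such that, for every $t<1$, the triangle $T_t$ is visible in some base with at least $j$ frozen nodes. Theorem~\ref{thm:slides} shows that $j\ge0$.

Suppose first that $j$ is the total number of nodes. We then have base diagrams of area $\vol/2$ and perimeter $x_0+y_0$ which contain $T_t$, with $t\to1$. So the polygons and their axis edges converge to those of $T_1$. A polygon that occurred infinitely often would equal $T_1$, and its perimeter would exceed $x_0+y_0$. The convergence is therefore nontrivial, as required.

It remains to rule out a smaller value of $j$. In that case there is $t_0<1$ such that $T_{t_0}$ is not visible in any base with more than $j$ frozen nodes. Choose $t_k\to1$ and bases $B_k$ with $j$ frozen nodes in which $T(x,y):=T_{t_k}$ is visible. We suppress $k$ from the notation. For all $z'$ in some open interval around $z$, and all large $k$, the largest triangle of slope $z'$ in $T(x,y)$ contains $T_{t_0}$. Call the rational $z'$ in this interval {\bf admissible}. The sweep of admissible slope from that triangle must end in case (b) of Proposition~\ref{prop:sweep}. We will show that this is impossible.

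\subsection*{An inequality from the angle}
The frozen corners lie on the boundary arc from $X=(x,0)$ to $Y=(0,y)$. Let $e$ and $e'$ be the primitive counterclockwise directions of the boundary at $X$ and $Y$. Developing the boundary from the $u$-axis, we have $e=(1,0)$ and $e'=(\alpha,\beta)$, and $Y$ appears at some point $Y'$. Developing it from the $v$-axis, we have $e'=(0,-1)$ and $e=(-\beta,-\alpha')$. Here $\alpha,\alpha',\beta$ are integers that depend on $k$.

Consider the end of a sweep of admissible slope $z'$, in a chart at the point where the ends meet. Let $r_X$ and $r_Y$ be the directions of the chord there, equal to $(-1,z')$ and $(1,-z')$ in the two developments. Since $H$ increases along both arcs, the boundary is locally convex, and the outer sector has positive angle, the counterclockwise order of directions is
\[ e\le e'<r_Y<r_X<-e. \]
We have $\det(e,e')=\beta$, $\det(e,r_X)=z'$, $\det(e',r_Y)=1$, $\det(e',r_X)=\alpha z'+\beta$ and $\det(e,r_Y)=\alpha'+\beta z'$. The order and the Pl\"ucker relation give
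\begin{equation}\label{eq:plucker}
\beta\ge0,\qquad \alpha z'+\beta>0,\qquad (\alpha z'+\beta)(\alpha'+\beta z')=z'+\beta\det(r_Y,r_X)\ge z'.
\end{equation}
The last inequality is strict if $\beta>0$. If $\beta=0$, there are no frozen corners and $\alpha=\alpha'=1$.

\subsection*{An inequality from the area}
Fix an admissible $z_+>z$. Let $z'=z-d<z$ be admissible, and put $H=z'u+v$. The sweep of slope $z'$ starts from $T(x,z'x)$. Stop it as soon as the ends meet or the upper end reaches $Y$. The upper end is then $(0,y-\sigma)$ with $\sigma\ge0$, and the other end $W=(u,v)$ has $z'u+v=y-\sigma$. The vector $W-X$ lies in the cone spanned by $e$ and $e'$. By \eqref{eq:plucker} for $z_+$, we get $z_+(u-x)+v\ge0$, and hence
\[ u\ge x\,\frac{z_+-z}{z_+-z'}. \]
The swept polygon contains the quadrilateral with vertices $O,X,W,(0,y-\sigma)$, so
\begin{equation}\label{eq:area}
\vol\ge xv+u(y-\sigma)=xy-x\sigma+u(xd-\sigma).
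\end{equation}
As $xy\to\vol$, it follows that $\sigma$ is bounded away from zero for large $k$. So the ends have met, $W=Y'+\sigma e'$, and
\begin{equation}\label{eq:height}
xd-\sigma=H(Y'-X)+\sigma(\alpha z'+\beta),
\end{equation}
where both terms on the right are nonnegative. Thus $\alpha z'+\beta$ is bounded. Together with $\beta\ge0$ and $\alpha z_++\beta>0$, this bounds $\alpha$ and $\beta$. Exchanging the axes bounds $\alpha'$. We pass to a subsequence on which all three are constant.

By \eqref{eq:plucker}, $\alpha z+\beta>0$. Since $Y'-X$ lies in the cone spanned by $e$ and $e'$, equation \eqref{eq:height} gives $\limsup_k|Y'-X|\le Cd$, with $C$ independent of small $d$. Hence $Y'-X\to0$. Now let $k\to\infty$ in \eqref{eq:area} and \eqref{eq:height}, with $z'$ fixed. We obtain
\[ \sigma=\frac{x_0d}{1+\alpha z'+\beta},\qquad (x_0+\sigma\alpha)(\alpha z'+\beta)\le x_0. \]
Letting $d\to0$ gives $\alpha z+\beta\le1$. Exchanging the axes gives $\alpha'+\beta z\le z$.

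\subsection*{Conclusion}
By \eqref{eq:plucker}, both inequalities are equalities:
\[ \alpha z+\beta=1,\qquad \alpha'+\beta z=z. \]
If $\beta=1$, then $\alpha=\alpha'=0$, which contradicts the strict inequality in \eqref{eq:plucker}. If $\beta\ge2$, then $z$ is rational, hence admissible, and the strict inequality fails for $z'=z$. If $\beta=0$, then $z=1$, and the sweep of slope $1$ ends with $T(\per/2,\per/2)=T(x_0,y_0)$. This triangle has area $\vol/2$, contrary to (b). This proves Theorem~\ref{thm:main}. \qed

\section{The details of Proposition~\ref{prop:sweep}}\label{sec:details}

Rescale $H$ so that it is a primitive integral function. The {\bf mass} of a primitive vector $w$ is the integer $|H(w)|$.

We allow several nodes to be slid into the same interior point $P$. A neighborhood of $P$ is then an integral affine cone, in which each node is recorded by the {\bf ray} along which it arrived. For a node that was already at $P$, we use either half of its eigenline. Arbitrarily short slides along the rays separate the nodes again. They also make $P$ regular, and identify the cone piecewise linearly with $\R^2$. We call this the {\bf flat chart}. Sliding one node through $P$ and back from the other side leaves the cone unchanged, and replaces its ray by the opposite ray of the flat chart. We call this a {\bf flip}.

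In the flat chart, a straight line of the cone is bent towards the origin wherever it crosses a ray. It follows that
\begin{itemize}
\item[$(*)$] a half-plane of the cone appears in the flat chart as a sector of angle at least $\pi$, with equality only if no ray lies in its interior.
\end{itemize}
If $P$ is an interior point of the chord, the swept polygon occupies a half-plane $\Pi$ of the cone. The complementary closed sector is the {\bf outer sector}.

\begin{lemma}\label{lem:flip}
{\rm(i)} If the outer sector has positive angle, finitely many flips remove all rays from the interior of $\Pi$.

{\rm(ii)} If the outer sector is a single ray, flips produce a ray that lies along the chord or arbitrarily close to it.
\end{lemma}
\begin{proof}
Normalize $H(P)=0$. In the flat chart, the line $H=-1$ of $\Pi$ bounds an unbounded convex region $U$ that contains the outer sector. The vertices of $U$ are the points $w/h$, where $w$ is the primitive vector of a ray in the interior of $\Pi$ and $h$ is its mass.

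For (i), choose linear coordinates $(s,r)$ with the positive $r$-axis in the interior of the outer sector. Then $U=\{r\ge g(s)\}$ for a convex function $g$ on $\R$ with $g(0)<0$. Take a vertex $(s,g(s))$ with $|s|$ minimal. The function $g$ is affine on $[-|s|,|s|]$, so $g(s)+g(-s)=2g(0)<0$. The negative of this vertex is therefore interior to $U$. So flipping its ray either lowers its mass or takes it out of the interior of $\Pi$. The other rays are unchanged in the cone. As masses are positive integers, this process terminates.

For (ii), take the outer ray as the positive $r$-axis. The two unbounded sides of $U$ are parallel to it at affine distance one, so we may assume that they lie on $s=\pm1$. If some vertex has $|s|<1$, the argument above gives a flip that lowers a mass or produces a ray along the chord. Otherwise the only vertices are $(\pm1,g(\pm1))$, and $g(1)+g(-1)<0$. Flipping a ray through $(1,g(1))$ then gives a ray that meets the side $s=-1$ above $(-1,g(-1))$. This ray has the same mass, and it has turned in $\Pi$ towards a fixed end of the chord. Unless a ray along the chord appears, eventually only flips of this second kind occur. A closed subsector of the interior of $\Pi$ contains finitely many lattice vectors of each mass, so some ray approaches the chord.
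\end{proof}

\begin{lemma}\label{lem:collide}
Suppose that nodes carried by the chord collide at $P$ along at least two distinct rays, and that the outer sector has positive angle. Suppose that flips move all their rays into the interior of the outer sector. Then the sum of the squares of their masses is smaller after the collision than before it.
\end{lemma}
\begin{proof}
Just before or after the collision, the chord seen from the unswept side is a broken line near $P$. Let $e_0,\dots,e_n$ be the primitive directions of its sides. The first and last are those of the sides of the outer sector, so they are the same before and after, and the total turning is less than $\pi$. The monodromy formula gives
\[ e_i-e_{i-1}=h_iw_i,\qquad |\det(e_{i-1},e_i)|=h_i^2, \]
where $w_i$ is the primitive forward direction of the $i$th node and $h_i$ is its mass. So $\sum h_i^2$ is twice the area of the polygon with vertices $0,e_0,\dots,e_n$. Before the collision the $w_i$ converge, so the chain $e_0,\dots,e_n$ bends away from the origin and $\sum h_i^2>|\det(e_0,e_n)|$. Afterwards they diverge or are parallel, so $\sum h_i^2\le|\det(e_0,e_n)|$.
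\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sweep}]
Move the hypotenuse outwards, parallel to itself, with its ends following the boundary. When it meets a node with transverse eigenline, slide that node forwards so that it stays on the chord. In the plane of $S_t$, such a node travels along a straight line. The slides do not alter the part of the base that has not yet been swept. We continue until one of the following events occurs, and we deal with the first one on the list that applies.

\smallskip
\noindent(1) {\it A node reaches an end of the chord.} This gives (a).

\smallskip
\noindent(2) {\it An interior point of the chord reaches the boundary, or the chord shrinks to a point.} A half-plane fits at a boundary point only if the boundary is straight there and no node has arrived there. So in the first case the chord lies in the boundary near that point, and hence along its whole length. In both cases $S_t$ covers the base. Since there is at least one node, (1) has occurred.

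\smallskip
\noindent(3) {\it Two interior points of the chord are identified.} By $(*)$, the two half-planes fill the cone at their common image, and any rays there lie along the chord. Thus the two parts of the chord coincide nearby, with opposite orientations. The identification propagates in both directions. In one direction it continues until the two ends of the chord meet. In the other it reaches a point $P$ whose outer sector is a single ray. Apply Lemma~\ref{lem:flip}(ii) at $P$. A ray close to the chord runs straight through $S_t\smallsetminus T$ to the boundary. If instead a ray lies along the folded chord, the last node on the fold can be slid along it to the boundary. Either way we get (a).

\smallskip
\noindent(4) {\it The ends of the chord meet.} The angle between them is positive, since otherwise (3) occurs. This gives (b).

\smallskip
\noindent(5) {\it The chord meets a new node, or nodes on it collide.} Apply Lemma~\ref{lem:flip}(i) at every singular point on the chord. If all rays now point into the interiors of the outer sectors, slide the nodes out along them and resume the sweep. Otherwise some ray lies along the chord. Slide off the nodes whose rays do not. The chord is then the eigenline of the remaining ones, and the outermost of them can be slid to the boundary. This gives (a).

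\smallskip
The chord meets a new node only finitely often. In between, each collision lowers a positive integer, by Lemma~\ref{lem:collide}. So (5) occurs finitely often. The boundary has finite length, so the sweep ends.

Finally, suppose that there are no frozen nodes and the ends have not met. Then $S_{t_*}=T(x',y')$, and the sweep ended in (1) or (5). In (5) the hypotenuse is an eigenline. In (1) a node arrived at an end of the hypotenuse from inside the triangle, so its line joins the two legs. In both cases the line is $pu+qv=a$ with $p,q>0$ and $a=\min(px',qy')$. Now (F4) gives the required class; in case (1) we apply it slightly before time $t_*$.
\end{proof}

\section{Rational Classes with Irrational Accumulation Point}\label{sec:irr}

In this section we prove Theorem~\ref{thm:rigid}(i). We may assume that $\om$ is integral and $M\ne\CP^2$. Write $(x,y)=(x_0,y_0)$. These numbers and their ratio are irrational, and $\per^2>4\vol$. The proof is an algebraic version of the sweep, in which a node with eigenline $pu+qv=\om\cdot A$ is replaced by the triple $(A;p,q)$. It is independent of Sections~\ref{sec:result}--\ref{sec:details}.

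\subsection{Exceptional bases}
Let
\[ \Lambda=\{(A;p,q)\in H_2(M;\Z)\oplus\Z^2\mid c_1\cdot A=p+q\},\qquad \chi\bigl((A;p,q),(A';p',q')\bigr)=pq'-A\cdot A'. \]
The rank of $\Lambda$ is $N=b_2(M)+1$. An {\bf exceptional basis} is a list $\bE_1,\dots,\bE_N$ in $\Lambda$ with $\chi(\bE_i,\bE_i)=1$ and $\chi(\bE_j,\bE_i)=0$ for $j>i$. It is a basis of $\Lambda\otimes\R$. For consecutive elements $\bE,\bE'$, put $m=\chi(\bE,\bE')=pq'-p'q$. The list stays exceptional if we change a sign, or make one of the {\bf mutations}
\begin{equation}\label{eq:mut}
(\bE,\bE')\mapsto(\bE',\bE-m\bE'),\qquad (\bE,\bE')\mapsto(\bE'-m\bE,\bE).
\end{equation}

\begin{lemma}\label{lem:initial}
There is an exceptional basis made of two consecutive blocks. In the first, $q=1$ and the areas $\om\cdot A$ are nonincreasing and lie in $(0,y)$. In the second, $p=1$ and the areas are nondecreasing and lie in $(0,x)$.
\end{lemma}
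\begin{proof}
We first find a fiber class $F$, of area $f$, and a section class $S$ with $S\cdot F=1$, $c_1\cdot S=S^2+2$ and
\[ 0<\om\cdot S\le\sigma:=\per-2f. \]
For $S^2\times S^2$, take the two factors. Otherwise choose a standard basis $L,L_1,\dots,L_n$ in which $\om=bL-\sum b_iL_i$ is reduced \cite{KK}. This means that $b_1\ge b_2\ge\cdots$ and $b\ge b_1+b_2+b_3$, where missing $b_i$ are zero. Put $F=L-L_1$, and for this computation normalize $f=1$. If $\sigma\ge1$, take $S=L_1+kF$ for a suitable integer $k$. Suppose then that $-2<\sigma<1$. We have
\[ \sigma=1+2b_1-\sum_{i\ge2}b_i,\qquad \per^2-4\vol=\sigma^2+4-4\sum_{i\ge2}b_i(1-b_i). \]
If $b_1-b_2\ge\sigma$, then $\sum_{i\ge3}b_i\ge1+b_2+|\sigma|$. Since $b_3\le b_2$ and $b_2+b_3\le1$, this gives
\[ \sum_{i\ge2}b_i(1-b_i)\ge b_2(1-b_2)+(1-b_3)(1+b_2+|\sigma|)\ge1+|\sigma|/2. \]
So $\per^2-4\vol\le\sigma^2-2|\sigma|\le0$, a contradiction. Hence $0\le b_1-b_2<\sigma$, and we take $S=c_1-2F-(L_1-L_2)$.

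For $i\ge2$, let $G_i$ be whichever of $L_i$ and $F-L_i$ has $G_i\cdot S=1$. List the elements $(G_i;0,1)$ by decreasing area, and follow them by
\[ (S;1,c_1\cdot S-1),\qquad (S+F;1,c_1\cdot S+1),\qquad (c_1-F;1,c_1^2-3). \]
Direct computation shows that this is an exceptional basis. The $G_i$ have area less than $f<y$. The last three areas are nondecreasing and lie in $(0,\per-f]$.

As long as the last element $\bE=(A;1,q)$ has area greater than $x$, delete it and put $\bE^*=(c_1-A;c_1^2-2-q,1)$ at the front. We have $\chi(\bE^*,\bE^*)=1$, and $\chi(\bE',\bE^*)=-\chi(\bE,\bE')=0$ for the other elements $\bE'$. The area of $\bE^*$ is $\per-\om\cdot A\in[f,y)$. No area equals the irrational number $x$, so we end with the required basis.
\end{proof}

\subsection{The algebraic sweep}
For $\bE=(A;p,q)$ with $\chi(\bE,\bE)=1$, define its {\bf mass} and {\bf position} by
\[ h=px-qy,\qquad s(t)=\frac{\om\cdot A-tqy}{h}. \]
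Here $h\ne0$, since $p=q=0$ would contradict $A^2\equiv c_1\cdot A \pmod 2$. The line $pu+qv=\om\cdot A$ meets the hypotenuse of $T(tx,ty)$ when $0\le s(t)\le t$. For consecutive elements, the velocities satisfy
\[ \dot s-\dot s'=\frac{m\,xy}{hh'}. \]

We let $t$ increase from $0$, starting from the basis in Lemma~\ref{lem:initial}. Between its two blocks we keep a block of {\bf active} elements, which is empty at first. Active elements have positive masses and nondecreasing positions in $[0,t]$. We make two kinds of moves.

\smallskip
\noindent{\it Entry.} At time $t=\om\cdot A/y$, the last element of the first block has position $0$. At time $t=\om\cdot A/x$, the first element of the last block has position $t$. We then make that element active, changing its sign if necessary. All entry times lie in $(0,1)$.

\smallskip
\noindent{\it Collision.} Suppose that consecutive active elements $\bE,\bE'$ have the same position at a time $t<1$, and $m>0$. The nonzero element $\bG=h'\bE-h\bE'=(A;p,q)$ has $tpx=tqy=\om\cdot A$. By the Hodge inequality,
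\begin{equation}\label{eq:gap}
h^2+h'^2-mhh'=\chi(\bG,\bG)=\frac{(\om\cdot A)^2}{t^2\,\vol}-A^2>0.
\end{equation}
Also $h\ne h'$, as $m\ne0$. We replace the heavier element using \eqref{eq:mut}, and choose the sign that makes the new mass positive. The position is unchanged. Say $h>h'$. If $h>mh'$, the mass drops by at least $h'$ and the new pair moves apart. Otherwise the new mass is $mh'-h$, which is less than $h'^2/h<h'$ by \eqref{eq:gap}, and the new pair is still colliding. In that case we mutate the same pair again before making any other move.

\smallskip
No active element leaves $[0,t]$ at a time $t<1$. Indeed, if $s(t)=0$ and $\dot s<0$, then $p,q>0$ and $\om\cdot A=tqy<\min(px,qy)$, contrary to Lemma~\ref{lem:obs}. If $s(t)=t$ and $\dot s>1$, then $p,q<0$, and $-\bE$ gives the same contradiction. So whenever no move applies, $t$ can be increased.

\begin{lemma}\label{lem:finite}
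Only finitely many moves occur for $t<1$.
\end{lemma}
\begin{proof}
The masses are bounded, since collisions lower them. Let $\bE$ be active at time $t$, and put $a=\om\cdot A$. The numbers $tpx-a$ and $tqy-a$ lie in $[-h,h]$ and have opposite signs. By the Hodge inequality, $(tpx)(tqy)=t^2\vol\,(A^2+1)\le t^2(a^2+\vol)$. Hence $(1-t^2)a^2\le h|a|+h^2+\vol$, so
\begin{equation}\label{eq:bound}
(1-t^2)|a|\le h+\sqrt{(1-t^2)(h^2+\vol)}.
\end{equation}
For $t$ in a compact subinterval of $(0,1)$, this bounds $a$, then $p$ and $q$, and then $A$. So only finitely many elements can be active in that interval. Every mutation lowers the total mass, so the interval contains finitely many moves.

Suppose that the moves accumulate at $t=1$. We regard a mutation as changing the heavier element and keeping the other. This gives $N$ sequences of elements, each with nonincreasing masses. Call a sequence {\bf light} if its masses tend to $0$. The number
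\[ \kappa(\bE):=\vol\cdot(p+q)-\per\cdot a=y(px-a)+x(qy-a) \]
is an integer, because $\om$ is integral. By \eqref{eq:bound}, an element active at a time $t\ge1/2$ has $|\kappa|\le C(h+\sqrt{1-t})$ for a constant $C$. So all late elements of light sequences have $\kappa=0$, which says that $s(1)=y/\per$. Two such elements cannot collide before time $1$. But a light sequence is changed infinitely often, and at late times its partner, having smaller mass, is also light. Hence there are no light sequences.

The masses are thus bounded below by some $\mu>0$. Each run of mutations of one pair ends with a step that lowers the total mass by at least $\mu$. So there are finitely many runs.
\end{proof}

\subsection{The final position}
By Lemma~\ref{lem:finite}, we obtain an exceptional basis with masses $h_i>0$ whose positions at time $1$ satisfy $0\le s_1\le\dots\le s_N\le1$. If $s_1=0$, then $\om\cdot A=qy$, so $q=\om\cdot A=0$ by irrationality. Then $A^2=-1$ and $c_1\cdot A=p>0$, contrary to (F2). So $s_1>0$. The same argument applied to $-A$ gives $s_N<1$.

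\begin{lemma}\label{lem:final}
We have $s_1=\dots=s_N$.
\end{lemma}
\begin{proof}
The element $\Omega=(\om;y,x)$ lies in $\Lambda\otimes\R$. It satisfies $h(\Omega)=\chi(\Omega,\Omega)=0$ and
\[ \chi(\Omega,\bE_i)=-h_is_i,\qquad \chi(\bE_i,\Omega)=h_i(1-s_i). \]
On $\ker h$ the form $\chi$ is symmetric. An element $\bG\in\ker h$ with $\chi(\Omega,\bG)=0$ has $px=qy=\om\cdot A$, so the Hodge inequality gives
\begin{equation}\label{eq:hodge}
\chi(\bG,\bG)\ge0,\quad\text{with equality only if $\bG\in\R\Omega$.}
\end{equation}
Write $\Omega=\sum\lambda_i\bE_i$ and $M_k=\sum_{i\le k}\lambda_ih_i$, so that $M_0=M_N=0$. As $\lambda_1=\chi(\Omega,\bE_1)<0$ and $\lambda_N=\chi(\bE_N,\Omega)>0$, both $M_1$ and $M_{N-1}$ are negative. Summation by parts gives
\[ 0=\chi(\Omega,\Omega)=\sum_{i=1}^{N-1}M_i(s_{i+1}-s_i). \]
It therefore suffices to show that $M_i<0$ for all $0<i<N$.

Suppose not. Let $k$ and $l$ be the first and last indices in this range with $M_i\ge0$. Define two elements of $\ker h$ by
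\[ \bG=\sum_{i<k}\lambda_i\bE_i-\frac{M_{k-1}}{h_k}\bE_k,\qquad \bG'=\frac{M_{l+1}}{h_{l+1}}\bE_{l+1}+\sum_{i>l+1}\lambda_i\bE_i. \]
Since $\chi$ is triangular, $\chi(\bG',\bG)=0$ and
\begin{align*}
\chi(\bG,\bG)-\frac{M_{k-1}M_k}{h_k^2}&=\chi(\Omega,\bG)=\sum_{0<i<k}M_i(s_{i+1}-s_i)\le0,\\
\chi(\bG',\bG')-\frac{M_lM_{l+1}}{h_{l+1}^2}&=\chi(\bG',\Omega)=\sum_{l<i<N}M_i(s_{i+1}-s_i)\le0.
\end{align*}
So $\chi$ is negative semidefinite on the plane spanned by $\bG$ and $\bG'$. This plane contains a nonzero vector annihilated by $\chi(\Omega,\cdot)$, so by \eqref{eq:hodge} it contains $\Omega$. Comparing the coefficients of $\bE_1$ and $\bE_N$ gives $\Omega=\bG+\bG'$. The two sums displayed above then add up to zero, so $\chi(\Omega,\bG)=0$. Now \eqref{eq:hodge} makes $\bG$ a nonzero multiple of $\Omega$. This is impossible, because $\bG$ does not involve $\bE_N$.
\end{proof}

Let $s$ be the common position. The linear identity $\om\cdot A=s\,px+(1-s)\,qy$ holds on a basis, and hence on all of $\Lambda$. Applying it to $(A;0,0)$ shows that $\om\cdot A=0$ whenever $c_1\cdot A=0$. So $\om$ is a multiple of $c_1$, which proves Theorem~\ref{thm:rigid}(i). \qed

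\section{Rational Accumulation Points}\label{sec:rat}

In this section we prove Theorem~\ref{thm:rigid}(ii). Let $\acc(M)=p_0/q_0$ in lowest terms, and rescale so that $(x_0,y_0)=(2q_0,2p_0)$. Let $k$ be the length of $\bw(q_0,p_0)$. For $(x,y)$ near $(x_0,y_0)$, put
\[ \delta=|q_0y-p_0x|,\qquad \eta=4p_0q_0-p_0x-q_0y. \]
We speak of the {\bf right side} or {\bf left side} according as $y/x$ is greater or less than $p_0/q_0$. The left side is relevant only when $p_0>q_0$. On each side, $\bw(x,y)=(w_1,\dots,w_k,\bw(\delta,w_k))$, where $w_1,\dots,w_k$ are linear in $(x,y)$. Set
\[ \alpha=\om-\sum_{i\le k}w_iE_i, \]
and let $F$ be the value of $\alpha$ at $(x_0,y_0)$. Then $F$ is nef by (F3), and
\begin{equation}\label{eq:deltaeta}
F^2=0,\qquad c_1\cdot F=2,\qquad \alpha\cdot F=\delta+\eta,\qquad \vol-xy=2\eta+\frac{\delta^2-\eta^2}{4p_0q_0}.
\end{equation}

\subsection{A ruling}
Realize $M$ as a complex surface with an irreducible nodal anticanonical curve $D$: either $\CP^1\times\CP^1$, or the blowup of $\CP^2$ at very general points of a nodal cubic. Realize $M_k$ as the minimal resolution $Z$ of the $(p_0,q_0)$-weighted blowup at the node. The reduced preimage of $D$ is an anticanonical cycle. It consists of the last exceptional curve $E_k$ and a chain $R$ that contains the proper transform $\widetilde D$.

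The other curves of $R$ have square at most $-2$, and they are labelled by the vectors $(p,q)$ of the toric resolution. Those with $p/q<p_0/q_0$ form the {\bf lower chain}, and the rest form the {\bf upper chain}. The lower chain is empty exactly when $p_0=q_0$, and the upper chain exactly when $q_0=1$. The curve $E_k$ has label $(p_0,q_0)$. As the points are very general, every negative curve outside the cycle is a $(-1)$-curve, and meets the cycle once \cite[\S4]{GHK}. The toric description gives two facts.
\begin{itemize}
\item We have $\alpha\cdot\widetilde D=\per-x-y$, and $\alpha$ vanishes on the other curves of $R$, except that $\delta$ is added at one end of $R$. This is the upper end on the right side, and the lower end on the left side.
\item A $(-1)$-curve $\Gamma$ meeting the curve labelled $(p,q)$ has class $A-\sum m_iE_i$, where $(m_i)=\bw(q,p)$, and $\alpha\cdot\Gamma=\om\cdot A-\min(px,qy)$.
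\end{itemize}

\begin{lemma}\label{lem:ruling}
The class $F$ is the fiber class of a ruling of $Z$.
\end{lemma}
\begin{proof}
The class $F$ vanishes on the curves of $R$, and $F\cdot E_k=2$. It is nonnegative on $(-1)$-curves by (F1), and on curves of nonnegative square by the Hodge index theorem. So it is nef on $Z$ in the algebraic sense. Since $F^2=0$ and $c_1\cdot F>0$, the cone theorem gives an extremal curve $\Gamma$ with $c_1\cdot\Gamma>0$ and $F\cdot\Gamma=0$. If $\Gamma$ is a $(-1)$-curve, contract it and repeat. Eventually $\Gamma$ is the fiber of a ruling. Then $F$ is proportional to $\Gamma$, and $c_1\cdot F=2$ gives equality.
\end{proof}

Contracting $Z$ to a Hirzebruch surface gives disjoint exceptional classes $G_j$ orthogonal to $F$. On further blowups we add the new exceptional classes to this list. The exceptional classes orthogonal to $F$ are exactly the $G_j$ and $F-G_j$. We call them {\bf vertical}. For any class $\gamma$, put $f=\gamma\cdot F$ and $e_j=\gamma\cdot G_j$. Then
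\begin{equation}\label{eq:I1}
\gamma^2=f\,c_1\cdot\gamma-2f^2+\sum e_j(f-e_j).
\end{equation}
Let $C$ be exceptional, with $n=C\cdot F>0$ and $m_j=C\cdot G_j\in[0,n]$. Expanding the square of $fC-n\gamma\in F^\perp$ gives
\begin{equation}\label{eq:I2}
2fn\,\gamma\cdot C=n^2\gamma^2+\sum(fm_j-ne_j)^2-f^2.
\end{equation}

Fix a side. For commensurable $x,y$, let $\widehat\alpha=\om-\sum w_iE_i$, where now the sum is over all weights. If $E(x,y)$ fits, then $\widehat\alpha$ is nonnegative on all vertical classes. This says that $0\le\alpha\cdot G_j\le\alpha\cdot F$ on $Z$ and $\eta\ge0$. These are finitely many homogeneous linear inequalities in $(\delta,\eta)$ with rational coefficients. They hold when $\eta/\delta$ is large, since then $E(x,y)\subset E(x_0,y_0)$. So they are equivalent to
\[ \eta\ge\eta_0\delta \]
for some rational $\eta_0\ge0$. It suffices to prove that $\widehat\alpha$ is nef on the line $\eta=\eta_0\delta$, for small rational $\delta>0$. For then, by continuity, this line is the boundary of the set of ellipsoids that fit on this side, and $c_M$ is affine there.

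If $\eta_0>0$, then \eqref{eq:deltaeta} gives $\widehat\alpha^2\ge(\widehat\alpha\cdot F)^2$ for small $\delta$, and $\widehat\alpha$ is nef by \eqref{eq:I2}. It remains to treat $\eta_0=0$.

\subsection{The case $\eta_0=0$}

\begin{lemma}\label{lem:types}
If $\eta_0=0$, then we are on the right side and $q_0=1$. Put $P=p_0$. The $G_j$ on $Z$ can be chosen so that, on the line $\eta=0$, the numbers $\alpha\cdot G_j/\delta$ are one of the following:
\begin{itemize}
\item[{\rm(A)}] five copies of $\frac12$, with $P=1$;
\item[{\rm(B)}] four copies of $\frac12$ and $P$ copies of $\frac1{2P}$, with $P\ge2$;
\item[{\rm(C)}] $6-P$ copies of $\frac12$ and $P$ copies of $\frac12-\frac1{2P}$, with $3\le P\le6$.
\end{itemize}
\end{lemma}
\begin{proof}
We work on the line $\eta=0$, where $\alpha\cdot F=\delta$ and $\alpha$ is nonnegative on vertical classes. The chain $R$ lies in a fiber $\Phi$. Since $E_k\cdot F=2$, the ends of $R$ have multiplicity one. The other components of $\Phi$ are $(-1)$-curves $\Gamma$ that meet $R$. None of them meets $\widetilde D$, because it would then be an exceptional class of $M$ with zero area. Let $\mu$ and $\mu_\Gamma$ be the multiplicities of $\widetilde D$ and $\Gamma$. The equation $\alpha\cdot\Phi=\delta$ reads
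\begin{equation}\label{eq:fiber}
\mu(\per-x-y)+\sum\mu_\Gamma\,\alpha\cdot\Gamma=0.
\end{equation}
On the left side $\per-x-y>0$, which is impossible. On the right side, $x=x_0-\delta/(2p_0)$ and $y=y_0+\delta/(2q_0)$. If $\Gamma$ meets the curve labelled $(p,q)$, then $\alpha\cdot\Gamma$ equals $p\delta/(2p_0)$ on the lower chain and $-q\delta/(2q_0)$ on the upper chain. So every $\Gamma$ meets the lower chain.

Suppose that $q_0>1$. By \eqref{eq:fiber}, some $\Gamma$ exists. The upper chain consists of curves of square at most $-2$ with no $\Gamma$ attached. So the multiplicities increase strictly from the upper end to $\widetilde D$, and $\mu\ge2$. Contract $\Phi$ onto its upper end, one $(-1)$-curve at a time. Let $G$ be the total transform of $\widetilde D$ at the stage when it is contracted. Then $G$ is vertical. The divisor $\Phi-\mu G$ is the pullback of the other components at that stage, so it is effective, contains the upper end, and does not contain $\widetilde D$.

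We claim that it also contains $\Gamma$. If not, $\Gamma$ has been contracted to a point of $\widetilde D$ that lies on no other component. The whole connected component of $\Phi\smallsetminus\widetilde D$ through $\Gamma$ is then contracted to this point, so all its multiplicities are divisible by $\mu$. But it contains the lower end, which has multiplicity one. This proves the claim. Hence $\alpha\cdot\Phi\ge\delta+\alpha\cdot\Gamma>\delta$, a contradiction.

So $q_0=1$, $k=P$ and $\mu=1$. Each reducible fiber other than $\Phi$ consists of two $(-1)$-curves that meet $E_P$ once and have area $\delta/2$. Let $g$ be the number of these fibers. Applying \eqref{eq:I1} to $E_P$ shows that exactly five of the $G_j$ have $G_j\cdot E_P=1$. If $P=1$, then $\Phi=\widetilde D$, and we get (A).

If $P\ge2$, the lower chain has labels $(1,1),\dots,(P-1,1)$. Choose $\Gamma$ meeting the label $(i,1)$ with $i$ maximal. Solving for the multiplicities from the lower end gives $\mu_\Gamma=P-i$. Then \eqref{eq:fiber} gives $i(P-i)\le P-1$. So $i\in\{1,P-1\}$ and $\Gamma$ is unique. Thus $\Phi$ has $P+1$ components and accounts for $P$ of the $G_j$. We may take these to be the $P$ mutually orthogonal classes obtained from $\Gamma=A-E_1-\dots-E_i$ by permuting $E_1,\dots,E_P$. They have area $i\delta/(2P)$, and $i$ of them meet $E_P$. So $g=5-i$, which gives (B) or (C).
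\end{proof}

\begin{lemma}\label{lem:nef}
In each of the cases {\rm(A)}, {\rm(B)} and {\rm(C)}, the class $\widehat\alpha$ is nef on the line $\eta=0$.
\end{lemma}
\begin{proof}
Put $\gamma=\widehat\alpha/\delta$, so that $f=1$ and $\gamma^2=1/(4P)$. Besides the numbers in Lemma~\ref{lem:types}, the $e_j$ include the {\bf tail} $\bw(1,w_k/\delta)$. Replacing $G_j$ by $F-G_j$ replaces $e_j$ by $1-e_j$. So we may assume that the tail consists of zeros and $\bw(r,1)$, with $0\le r\le\frac12$. Suppose that $\gamma\cdot C<0$ for an exceptional class $C$. Then $n>0$, and \eqref{eq:I2} and \eqref{eq:I1} give
\begin{equation}\label{eq:fail}
\frac{n^2}{4P}+\sum(m_j-ne_j)^2<1,\qquad \sum m_j(n-m_j)=2n^2-n-1.
\end{equation}

In case (A), the five halves contribute at least $5/4$ if $n$ is odd, and $n^2/4\ge1$ if $n$ is even.

In case (C), we have $n\le4$.
\begin{itemize}
\item If $n=1$, the six classes of Lemma~\ref{lem:types} contribute at least $1+1/(4P)$.
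\item If $n=2$, exactly five $m_j$ equal $1$. So one of the six classes has $m_j\in\{0,2\}$, and together they contribute at least $(1-1/P)^2+(P-1)/P^2=1-1/P$. Also $n^2/(4P)=1/P$.
\item If $n=3$, exactly seven $m_j$ lie in $\{1,2\}$. By \eqref{eq:fail}, these include the six classes, and no $m_j$ equals $3$. So the tail has a single nonzero entry $m\in\{1,2\}$, at a weight at most $r$. It contributes at least $m^2-6mr+9r\ge1$.
\item If $n=4$, then $P\ge5$. The six classes contribute at least $4/P$, and the total is at least $8/P$.
\end{itemize}
Each of these contradicts \eqref{eq:fail}.

In case (B), $n$ is even and $m_j=n/2$ on the four halves. Since $n^2<4P$, we have $2\le n\le P$. The $P$ small classes contribute $n^2/(4P)+\sum m_j(m_j-n/P)$. If one of these $m_j$ were positive, the total would be at least $1+n^2/(2P)-n/P\ge1$. So they all vanish. Let $\gamma_0$ be the class with $f=1$ and $\gamma_0^2=0$ whose $e_j$ are zero on the small classes and agree with those of $\gamma$ elsewhere. If $\gamma_0$ is nef, then \eqref{eq:I2} for $\gamma_0$ shows that the tail contributes at least $1$, and we are done.

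To see that $\gamma_0$ is nef, blow down the classes of size zero. On the five-fold blowup of $\CP^2$, let $F_1$ be a fiber class. Then $F_2=c_1-F_1$ is also a fiber class. For commensurable $a,b\ge0$, put
\[ \gamma(a,b)=\tfrac12(bF_1+aF_2)-\sum w_iE_i,\qquad (w_i)=\bw(a,b). \]
Then $\gamma_0=\gamma(1,r)$, with $F_1=F$. If $0<a\le b$, we have
\[ \tfrac12(bF_1+aF_2)-aE_1=\tfrac12\bigl((b-a)F_1+a(F_1+F_2-2E_1)\bigr). \]
Blowing down the class $F_1-E_1$, which has area zero, therefore turns $\gamma(a,b)$ into $\gamma(a,b-a)$. The case $b\le a$ is symmetric. By the Euclidean algorithm we reach a multiple of a fiber class, which is nef.
\end{proof}

This completes the proof of Theorem~\ref{thm:rigid}(ii). \qed

\section{Relation to Staircases}\label{sec:stairs}

\begin{proof}[Proof of Corollary~\ref{cor:reflexive}]
If $M$ has an infinite staircase, then it is unobstructed, and $\acc(M)$ is irrational by Theorem~\ref{thm:rigid}(ii). If $\om$ is a multiple of a rational class, then $M$ is monotone by Theorem~\ref{thm:rigid}(i), and $c_1^2=\per^2/\vol>4$. Conversely, the six monotone surfaces with $c_1^2\ge5$ have infinite staircases by \cite[Thm.~1.19]{AADT}.

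Now let $X_\Omega$ be a rational convex toric domain. Let $Z$ be the minimal resolution of the toric surface with polygon $\Omega$, and let $\om$ be the pullback of the polarization. Exceptional classes on $Z$ are effective, by Riemann--Roch. One of area zero would be supported on the exceptional locus, where $c_1\le0$, and this is impossible. So by (F1), $\om$ is the class of a symplectic form on $Z$, and we call the resulting manifold $M$. The negative weight expansion of $\Omega$ describes the pullback of $\om$ to a blowup of $Z$, so $c_{X_\Omega}=c_M$ by (F3). If this function has an infinite staircase, then $\om=\lambda c_1(Z)$. Hence the toric surface of $\Omega$ has ample Cartier anticanonical class, and $\Omega/\lambda$ is a translate of its anticanonical polygon, which is reflexive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}(i)]
Scale $H_{5/8}$ so that $\om=24L-15E_0$. Then $\per=57$ and $\vol=351$, so $x_0>7$ and $\acc>7$. Cremona moves reduce $(24;15,7^{\times7})$ to $(3;1)$, so $E(7,49)$ fits. This is optimal, because the quasi-perfect class $(3L-2E_0;6,1)$ has area $42$.

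Suppose that there are diagrams in standard position with $x=|OX|\ge7-o(1)$ and $y=|OY|\ge49-o(1)$. After nodal trades they have three nodes. Lemma~\ref{lem:obs} gives $x\le7$, and $x+y\le57$. So
\[ \Delta:=351-xy\ge351-x(57-x)\ge1. \]
Each diagram is therefore a quadrilateral $OXVY$ with one node at each of $X,V,Y$. Let $(q,-p)$ be the direction of the nodal ray at $Y$. The edge $YV$ has outward normal $(r,s)=(pq-1,q^2)$, and $\Delta=|YV|(sy-rx)$, where $|YV|$ is its affine length. If the ray met $OX$, then $qy\le px$, so $sy-rx\le x$. This would give $\Delta\le x(57-x-y)$, that is, $351\le x(57-x)$, which is false. So the ray meets $XV$, and mutating at $Y$ keeps $x$ and adds $|YV|$ to $y$. By repeating this, we may assume that $|YV|\to0$.

The toric orbifold of the quadrilateral has the same rational homology, intersection form, $c_1$ and $\om$ as $H_{5/8}$. Its edge $OY$ gives a rational class $D=dL-mE_0$ with
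\[ d^2-m^2=\zeta:=r/s,\qquad n:=3d-m=1+\zeta+1/s,\qquad 24d-15m=y. \]
Eliminating $d$ and $m$ gives $441\zeta=(2y-9n)(39n-4y)$. For $y\ge48$ and $n\le2$ the right side is less than $441(n-2)$, which is impossible. So $n>2$ and $r>0$. Now $\Delta\ge1$ forces $s\to\infty$.

The visible curve of the edge $YV$ in (F4) has class $sD$. Resolving its cusp gives a symplectic sphere of square zero, whose class is nef. So by (F3), $E(1,\zeta)$ fits for the symplectic class $D+\eps\om$, for every $\eps>0$. Apply Lemma~\ref{lem:obs} to $(3L-2E_0;6,1)$ and $(15L-4E_0;35,6)$. After passing to a limit along a subsequence, we have $\zeta=3d-m-1$, $49\le y\le50$ and
\[ (d-\tfrac32)^2-(m-\tfrac12)^2=1,\qquad 3d-2m\ge\min(6,\zeta),\qquad 15d-4m\ge\min(35,6\zeta). \]
If $\zeta<6$, then $7(3d-2m)=y-1-\zeta>42$, and so $15d-4m=6(1+\zeta)-(3d-2m)<6\zeta$. Thus in all cases $(d,m)$ lies in the triangle
\[ 3d-2m\ge6,\qquad 15d-4m\ge35,\qquad 24d-15m\le50. \]
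Its vertices are $(\frac{23}9,\frac56)$, $(\frac{10}3,2)$ and $(\frac{325}{129},\frac{30}{43})$. All three lie in the open convex set $d-\frac32>\sqrt{1+(m-\frac12)^2}$. So the triangle misses the hyperbola, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}(ii)]
Let $\theta=(5-\sqrt5)/2$, and let $M$ be the blowup of $\CP^2_{7+\theta}$ with sizes $3+\theta$ and $\theta$. Call its exceptional classes $L_1$ and $L_2$. Since $\theta^2=5\theta-5$, we have $(x_0,y_0)=(3,15+\theta)$. So $\acc(M)=5+\theta/3$ is irrational and lies in $(5,6)$. Also
\[ \bw(x_0,y_0)=(3^{\times5},\theta^{\times2},\bw(3-2\theta,\theta)). \]
Leaving the last block untouched and discarding zeros, Cremona moves give
\begin{gather*}
(7+\theta;3+\theta,3^{\times5},\theta^{\times3})\to(5+\theta;1+\theta,3^{\times3},\theta^{\times3},1^{\times2})\to(1+2\theta;1+\theta,\theta^{\times3},1^{\times2},(\theta-1)^{\times3})\\
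\to(1+\theta;\theta,1^{\times3},(\theta-1)^{\times3})\to(\theta;1,(\theta-1)^{\times4})\to(1;2-\theta,(\theta-1)^{\times2})\to(2-\theta;3-2\theta).
\end{gather*}
Restoring the last block, we get $(\tau^{-1};\bw(\tau^{-3},\tau))$, where $\tau$ is the golden ratio. This is the class of the full filling $c_{\CP^2}(\tau^4)=\tau^2$ of \cite{ball}. By (F3), $M$ is unobstructed.

The quasi-perfect classes $(3L-2L_1-L_2;5,1)$ and $(3L-2L_1;6,1)$ have areas $5x_0$ and $y_0$. By Lemma~\ref{lem:obs}, $c_M(z)\ge1/x_0$ on $[5,\acc(M)]$ and $c_M(z)\ge z/y_0$ on $[\acc(M),6]$. Both are equalities, because $E(x_0,y_0)$ fits. So $c_M$ has a single nonsmooth point near $\acc(M)$, and there is no infinite staircase.
\end{proof}

\end{document}
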